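# Large holes in the $d$-dimensional Fermi gas and the hard-to-soft edge transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The probability that a large region contains no particle of the free Fermi gas in $\mathbb R^d$ is found asymptotically for every $d\ge2$. For a ball of radius $R$ and a spherical Fermi sea it is determined up to a factor $1+O(R^{-1/3})$. This extends Dyson's large gap formula to all dimensions and proves the law $\exp(-\kappa_dR^{d+1})$ of Torquato, Scardicchio and Zachary. The expansion contains fractional powers of $R$, whose coefficients come from Painlevé II. It is obtained by following the hard edge recurrence in the parameter $a$ through the hard-to-soft edge transition. For any Lipschitz hole and any convex Fermi sea, the rate at order $R^{d+1}$ is shown to exist and is expressed through Monge–Ampère measures.

## 1. Introduction

Free fermions in $\mathbb R^d$ at zero temperature occupy all momenta in a bounded set $S$, the Fermi sea. Their positions form the determinantal point process with correlation kernel

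$$\Pi_S(x,y)=\frac1{(2\pi)^d}\int_Se^{i\xi\cdot(x-y)}\,d\xi. \tag{1.1}$$

We write $\Pi_S$ also for the orthogonal projection with this kernel. The probability that a bounded set $\Omega$ is empty is the Fredholm determinant

$$P(\Omega;S)=\det(1-\chi_\Omega\Pi_S\chi_\Omega).$$

It decreases when either set grows and is unchanged when either is translated. By dilation and Fourier transformation,

$$P(R\Omega;S)=P(\Omega;RS),\qquad P(\Omega;S)=P(S;\Omega). \tag{1.2}$$

Let $P_d(R)$ be its value when $S$ is the unit ball and $\Omega$ is a ball of radius $R$. For $d=1$, (1.1) is the sine kernel of random matrix theory, and

$$\log P_1(R)=-\tfrac12R^2-\tfrac14\log R+\tfrac1{12}\log2+3\zeta'(-1)+o(1). \tag{1.3}$$

This formula is due to Dyson [11]. Its constant was proved by Krasovsky [18] and Ehrhardt [12], and the analogue for general $\beta$ has recently been obtained [15].

Much less is known for $d\ge2$. Torquato, Scardicchio and Zachary [22] put forward the law $\log P_d(R)\sim-\kappa_dR^{d+1}$, with numerical support. Gouraud, Le Doussal and Schehr [16] factorized $P_d(R)$ into hard edge gap probabilities, and a large deviation calculation led them to $\kappa_d=2/((d+1)^2d!)$. We know of no counterpart of (1.3) for $d\geq 2$, and of no result giving the rate for holes of general shape in $\mathbb R^d$.

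We treat both questions. With $H_n=\sum_{j=1}^n1/j$, we prove that

$$\begin{aligned}\log P_d(R)={}&-\frac{2R^{d+1}}{(d+1)^2\,d!}+\frac{R^{d-1}}{(d-1)!}\left(-\frac{\log R}6+2\zeta'(-1)+\frac{H_{d-1}}4+\frac{d-2}{12(d-1)}\right)\\&+\frac{\mathfrak m}{(d-2)!}\,R^{d-5/3}+C_d+O(R^{d-7/3}).\end{aligned} \tag{1.4}$$

Here $\mathfrak m$ is the integral (3.12) of the Hastings–McLeod function, and $C_d$ is an explicit constant. Proposition 3 continues the expansion down to an error $O(R^{-1/3})$ in every dimension. In the plane the result is

$$\log P_2(R)=-\frac{R^3}9-\frac{R\log R}6+\Big(2\zeta'(-1)+\frac14\Big)R+\mathfrak m R^{1/3}+\frac{\zeta(3)}{4\pi^2}+O(R^{-1/3}). \tag{1.5}$$

Proposition 5 identifies $\lim R^{-d-1}\log P(R\Omega;S)$ whenever one of the two sets is a convex body and the other is a bounded Lipschitz domain.

The approach to (1.4) comes from Witte, Bornemann and Forrester [24]. They describe a hard edge quantity by a Painlevé system with recurrences under $a\mapsto a+1$, and then degenerate the system to Painlevé II by the hard-to-soft edge transition [7]. In our problem $a$ is the angular momentum. All its values occur together, and the transition takes place at $a\approx R$. Expansions of the transition to all orders are known when $R-a$ is at most of order $R^{1/3}$ [6], [25]. We need one that holds down to bounded $a$, and we obtain it by degenerating the recurrence itself.

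Section 2 reduces $\log P_d(R)$ to a sum over a positive solution of the recurrence. Section 3 carries out the scaling and the summation. Section 4 treats general shapes by comparison with a torus, where the theory of Berman, Boucksom and Witt Nyström [3], [4], [5] applies. Section 5 gives some checks, and the Appendix solves a linear equation.

## 2. Hard edge recurrences in $a$

### 2.1. Reduction to the hard edge

For $a>-1$ let $E_a(R)=\det(1-K_a)$, where $K_a$ acts on $L^2((0,R),r\,dr)$ with kernel

$$K_a(r,r')=\int_0^1J_a(\kappa r)J_a(\kappa r')\,\kappa\,d\kappa .$$

In the variable $r^2$ this is the hard edge kernel. Thus $E_a(R)$ is the limit as $N\to\infty$ of the probability that all $x_j$ exceed $R^2/4N$ under the Laguerre density proportional to $\prod_{j\le N} x_j^ae^{-x_j}\prod_{i<j}(x_j-x_i)^2$. We will use the known evaluations [13]

$$E_0=e^{-R^2/4},\qquad E_1=e^{-R^2/4}I_0(R). \tag{2.1}$$

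On spherical harmonics of degree $\ell$, the Fourier transform acts as the Hankel transform of order $\ell+d/2-1$. Hence, as in [21], [16],

$$P_d(R)=\prod_{\ell\ge0}E_{\ell+d/2-1}(R)^{g_d(\ell)},\qquad \sum_{\ell\ge0}g_d(\ell)z^\ell=\frac{1+z}{(1-z)^{d-1}}. \tag{2.2}$$

Put $q_a(R)=((1-K_a)^{-1}J_a)(R)$ and $w_a=1-q_a^2$. These functions are real analytic in $a>-1$ and $R>0$. Let a dot denote the derivative in $t=\log R$. Tracy and Widom [23] proved that

$$\frac{d^2}{dt^2}\log E_a=-R^2q_a^2,\qquad w_a\ddot q_a=q_a\big(a^2-\dot q_a^2-R^2w_a^2\big). \tag{2.3}$$

For $a\ge0$ the Neumann series gives $q_a=c_aR^a(1+O(R^2))$ as $R\to0$, with $c_a=2^{-a}/\Gamma(a+1)$. This estimate may be differentiated. By (2.1) and (2.3), $q_0=1$.

### 2.2. The mapping $a\mapsto a+1$

For integer $a$, equation (2.5) below is the discrete Painlevé II equation of the unitary matrix model [20]. Odd dimensions require half-integer $a$, and we also need positivity, so we give a proof.

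**Proposition 1.** *For $a>0$ we have $0<q_a<1$. For $a\ge0$,*

$$\dot q_a=aq_a-Rw_aq_{a+1},\qquad \dot q_{a+1}=-(a+1)q_{a+1}+Rw_{a+1}q_a. \tag{2.4}$$

*For $a\ge1$,*

$$w_a(q_{a+1}+q_{a-1})=\frac{2a}R\,q_a, \tag{2.5}$$

$$E_{a+1}E_{a-1}=w_aE_a^2. \tag{2.6}$$

*Proof.* Let $a>0$ and shift the Laguerre variables by $u=R^2/4N$. The finite $N$ gap probability becomes $e^{-R^2/4}$ times an integral of $\prod_j(x_j+u)^a$ against a fixed positive measure. The integrand is log-convex in $t$, and by Hölder's inequality so is the integral. Therefore $\log E_a+R^2/4$ is convex in $t$, which by (2.3) says that $w_a\ge0$. At a zero of $w_a$, (2.3) would give $\dot q_a^2=a^2$, so $w_a$ would change sign. Thus $w_a>0$.

Define $p=(aq_a-\dot q_a)/(Rw_a)$. Substitution shows that the differential equation for $q_a$ is equivalent to

$$\dot p=-(a+1)p+R(1-p^2)q_a .$$

Eliminating $q_a$ in place of $p$ shows that $p$ satisfies the second equation of (2.3) with parameter $b=a+1$. As $R\to0$ we have $p=O(R^b)$, and then the last display gives $p\sim c_bR^b$.

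So $p$ and $q_b$ solve the same equation $\ddot y-b^2y=F(t,y,\dot y)$, in which $F$ has Lipschitz constant $O(R^2)$ along these solutions. Both satisfy

$$y=c_bR^b+\int_{-\infty}^tb^{-1}\sinh b(t-t')\,F\,dt'.$$

Gronwall's inequality gives $p=q_b$ for small $R$, and analyticity gives it for all $R$. This proves (2.4) for $a>0$, and the case $a=0$ follows by continuity.

For $a\ge1$, (2.4) provides two expressions for $\dot q_a$. Their difference is (2.5). Their sum gives $(\log w_a)^{\cdot}=Rq_a(q_{a+1}-q_{a-1})$. Also by (2.4), $(Rq_aq_{a+1})^{\cdot}=R^2(q_a^2-q_{a+1}^2)$ for $a\ge0$. Integrating this from $R=0$ and using (2.3),

$$\frac d{dt}\log\frac{E_{a+1}}{E_a}=Rq_aq_{a+1}. \tag{2.7}$$

One more integration gives (2.6).

It remains to show that $q_a>0$. At finite $N$, the ratio $E_{a+1}/E_a$ is a constant times the mean of $\prod_jx_j$ conditioned on $\min_j x_j>u$. The Laguerre density is log-supermodular in the ordered variables, so by the FKG inequality this mean increases with $u$. By (2.7), $q_aq_{a+1}\ge0$.

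Suppose that $q_a$ has a first zero $R_0$. The second equation of (2.4) shows that $R^{a+1}q_{a+1}$ increases on $(0,R_0)$, so $q_{a+1}(R_0)>0$. The first then gives $\dot q_a(R_0)<0$. Hence $q_aq_{a+1}<0$ just beyond $R_0$, a contradiction. ∎

### 2.3. A single sum

Kapteyn's inequality [19, §10.14] implies $|J_a(az)|\le\exp(-\frac a3(1-z^2)^{3/2})$ for $0\le z\le1$. Therefore

$$\operatorname{tr}K_a\le R^2\exp\big(-\tfrac23(a-R)^{3/2}a^{-1/2}\big),\qquad a\ge R. \tag{2.8}$$

When the trace is at most $\frac12$ we have $-\log E_a\le2\operatorname{tr}K_a$. So (2.6) can be summed twice from infinity, giving

$$\log E_b=\sum_{j\ge1}j\log w_{b+j},\qquad b\ge0. \tag{2.9}$$

Inserting this in (2.2) replaces $g_d$ by $g_{d+2}$. For $d\ge2$ the result is

$$\log P_d(R)=\sum_{a\in d/2+\mathbb Z_{\ge0}}G_d(a)\log w_a,\qquad G_d(a)=\frac{2a}{d!}\prod_{i=1}^{d-1}\Big(a-\frac d2+i\Big)=\sum_n\gamma_na^n. \tag{2.10}$$

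Only positive $n\equiv d \pmod 2$ occur, and

$$\gamma_d=\frac2{d!},\qquad \gamma_{d-2}=-\frac{d(d-1)(d-2)}{24}\,\gamma_d .$$

Set $a_*=R+R^{1/3}\log R$. By (2.9), $q_a^2\le-\log w_a\le-\log E_{a-1}$. With (2.8) this shows that, for all $n$ and $N$,

$$\sum_{a>a_*-1}a^n|\log w_a|=O(R^{-N}). \tag{2.11}$$

## 3. Passage to the soft edge

### 3.1. Degeneration of the recurrence to PII

Put

$$h=R^{-2/3},\qquad \sigma=R^{-1/3}(R-a),\qquad q_a=\sqrt h\,Q(\sigma),$$

so that $a/R=1-h\sigma$. Then (2.5) becomes

$$(1-hQ^2)\,\delta^2Q=2Q^3-2\sigma Q,\qquad \delta^2Q=\frac{Q(\sigma+\sqrt h)-2Q(\sigma)+Q(\sigma-\sqrt h)}h. \tag{3.1}$$

At $h=0$ this is a rescaled Painlevé II equation. Let $Q_0(\sigma)=2^{1/3}q_{\rm HM}(-2^{1/3}\sigma)$, where $q_{\rm HM}$ is the Hastings–McLeod solution. It is known [17], [10] that $Q_0$ is smooth and positive on $\mathbb R$, and that

$$Q_0\sim2^{1/3}\mathrm{Ai}(-2^{1/3}\sigma)\quad(\sigma\to-\infty),\qquad Q_0\sim\sqrt\sigma\Big(1-\frac1{16\sigma^3}+\cdots\Big)\quad(\sigma\to\infty). \tag{3.2}$$

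The second formula is a complete expansion in powers of $\sigma^{-3}$.

Let $\mathcal S^\nu$ consist of the smooth functions on $\mathbb R$ with the following two properties.

- At $+\infty$ there is an expansion $\sum_{l\ge0}f_l\sigma^{\nu-3l}$, which may be differentiated any number of times.
- At $-\infty$ the function and each of its derivatives are $O(|\sigma|^CQ_0)$, with $C$ depending on the order.

By (3.2) and the differential equation, $Q_0\in\mathcal S^{1/2}$.

**Lemma 1.** *With $\delta^2$ replaced by its Taylor series, (3.1) has a formal solution $Q=\sum_{j\ge0}h^jQ_j$ with $Q_j\in\mathcal S^{1/2-2j}$.*

*Proof.* For $j\ge1$ the coefficient of $h^j$ reads $\mathcal LQ_j=f_j$, where

$$\mathcal L=-\frac{d^2}{d\sigma^2}+6Q_0^2-2\sigma .$$

The function $f_j$ is a linear combination of the terms

$$Q_{j-i}^{(2i+2)}\ \ (i\ge1),\qquad Q_{j_1}Q_{j_2}Q_{j_3}^{(2i+2)}\ \ (j_1+j_2+j_3+i=j-1),$$

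$$Q_{j_1}Q_{j_2}Q_{j_3}\ \ (j_1+j_2+j_3=j,\ \text{all indices}<j).$$

By induction each lies in $\mathcal S^{3/2-2j}$. The Appendix shows that $\mathcal L$ maps $\mathcal S^{\nu-1}$ onto $\mathcal S^\nu$. ∎

A similar expansion about $Q_0$ describes the edge of a trapped condensate [14].

### 3.2. Uniform validity

Let $\tilde q_a=\sqrt h\sum_{j\le J}h^jQ_j(\sigma)$ and $\tilde w_a=1-\tilde q_a^2$. We compare $\tilde q_a$ with $q_a$ by a discrete form of the argument of Brezis and Oswald [8].

**Proposition 2.** *Fix integers $N\ge1$ and $J\ge3N+3$. As $R\to\infty$, uniformly for $0\le a\le a_*$,*

$$w_a-\tilde w_a=\begin{cases}O(R^{-N}),&a\in\mathbb Z,\\ O(R^{-N}+R^{-a-1/2}),&a\in\mathbb Z+\frac12.\end{cases}$$

*Proof.* The range in question is $-\log R\le\sigma\le1/h$. On this range, enlarged by $1$ at each end, each $Q_j$ and each of its derivatives is bounded by $Q_0$ times a power of $\log R$. Hence $\tilde q_a>0$ and $\tilde q_{a\pm1}/\tilde q_a\to1$ uniformly. Also $\tilde q_a\to1$ for bounded $a$. Lemma 1 and Taylor's theorem give

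$$\tilde w_a\,\frac{\tilde q_{a+1}+\tilde q_{a-1}}{\tilde q_a}=\frac{2a}R+O(h^{J+1}). \tag{3.3}$$

In particular $\tilde w_0=O(R^{-N})$, and $\tilde w_a\sim a/R$ uniformly for $a\ge\frac12$.

Put $e_a=q_a^2-\tilde q_a^2=\tilde w_a-w_a$. For $a\ge1$, (2.5) and (3.3) give

$$\frac{q_{a+1}+q_{a-1}}{q_a}-\frac{\tilde q_{a+1}+\tilde q_{a-1}}{\tilde q_a}=\frac{2a}{R\tilde w_a}\,\frac{e_a}{w_a}+O(R^{-2N-1}).$$

Fix a lattice point $b\ge0$. Multiply by $e_a$ and sum over $b<a\le a_*$. On the left, each pair of neighbours contributes

$$e_a\Big(\frac{q_{a+1}}{q_a}-\frac{\tilde q_{a+1}}{\tilde q_a}\Big)+e_{a+1}\Big(\frac{q_a}{q_{a+1}}-\frac{\tilde q_a}{\tilde q_{a+1}}\Big)\le0 .$$

This inequality is the monotonicity of the gradient of the concave function $2\sqrt{yy'}$, at the points $(q_a^2,q_{a+1}^2)$ and $(\tilde q_a^2,\tilde q_{a+1}^2)$. It uses the positivity from Proposition 1.

Two unpaired terms remain. At the upper end $e_a$ is smaller than any power of $R$, by (2.11) and (3.2), and $q_{a+1}/q_a$ is bounded, by (2.5). The term at the lower end equals

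$$e_{b+1}\frac{q_b-\tilde q_b}{\tilde q_{b+1}}+e_{b+1}q_b\Big(\frac1{q_{b+1}}-\frac1{\tilde q_{b+1}}\Big).$$

Its second part is nonpositive, and its first part is at most $|e_be_{b+1}|/(\tilde q_b\tilde q_{b+1})$. Since $2a/(R\tilde w_a)\to2$, we conclude that for large $R$

$$\sum_{b<a\le a_*}\frac{e_a^2}{w_a}\le\frac35|e_be_{b+1}|+O(R^{-2N}). \tag{3.4}$$

Keeping only the first term on the left gives $|e_{b+1}|\le\frac35|e_b|w_{b+1}+O(R^{-N})$. Now $|e_b|\le1+o(1)$ and $w_{b+1}\le\tilde w_{b+1}+|e_{b+1}|$, with $\tilde w_{b+1}=O(1/R)$. Therefore

$$e_{b+1}=O\big(|e_b|/R+R^{-N}\big)\qquad\text{for each fixed }b. \tag{3.5}$$

After $N$ steps of (3.5) the error is $O(R^{-N})$. Then (3.4), with $w_a\le1$, gives the same bound for all larger $a$. It remains to estimate the initial error.

On the integers $q_0=1$, so $e_0=\tilde w_0=O(R^{-N})$.

On the half-integers, (3.5) already shows that $q_{3/2}\ge\frac12$ for large $R$. By (2.4),

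$$\frac{dq_{1/2}}{dR}\le\frac1{2R}-\frac{w_{1/2}}2 .$$

Suppose $w_{1/2}(R_1)\ge2/R_1$ for some large $R_1$. From then on $w_{1/2}$ increases and $q_{1/2}$ decreases at rate at least $1/(2R_1)$, which contradicts $q_{1/2}>0$. So $w_{1/2}<2/R$ and $e_{1/2}=O(1/R)$. Iterating (3.5) finishes the proof. ∎

### 3.3. Summation over $a$

With $\sigma_+=\max(\sigma,0)$, define functions $V_j$ by the formal identity

$$\log(1-hQ^2)-\log(1-h\sigma_+)=\sum_{j\ge1}h^jV_j(\sigma).$$

They decay rapidly at $-\infty$. For $\sigma>0$, (3.1) shows that the left side equals $-\log(1+h\,\delta^2Q/2Q)$. By Lemma 1, as $\sigma\to\infty$,

$$V_j\sim\sum_{l\ge0}v_{jl}\,\sigma^{-2j-3l},\qquad V_1=\sigma_+-Q_0^2=\frac1{8\sigma^2}+O(\sigma^{-5}). \tag{3.6}$$

Write $\Sigma_n(\alpha)=\sum_{a\in\alpha+\mathbb Z_{\ge0}}a^n\log w_a$, and let $\zeta(s,\alpha)$ be the Hurwitz zeta function.

**Lemma 2.** *Let $n\ge0$ be an integer and $\alpha\in\{1,\frac32,2,\dots\}$. For $J$ large enough,*

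$$\Sigma_n(\alpha)=-\frac{R^{n+1}}{(n+1)^2}-\zeta'(-n,\alpha)-\zeta(-n,\alpha)\log R+\mathcal I_n+O(R^{-1}), \tag{3.7}$$

*where*

$$\mathcal I_n=R^{n+1/3}\sum_{j=1}^Jh^j\int_{-\infty}^{1/h}(1-h\sigma)^nV_j(\sigma)\,d\sigma. \tag{3.8}$$

*For integer $\alpha$ the error is $O(R^{-2})$.*

*Proof.* By (2.11) and Proposition 2 with $N$ large, we may restrict the sum to $a\le a_*$ and replace $w_a$ by $\tilde w_a\sim a/R$. This costs the stated error.

Let $\theta$ be smooth, equal to $0$ for $\sigma\le1$ and to $1$ for $\sigma\ge2$. The functions $\hat V_j=V_j+(\theta\sigma^j-\sigma_+^j)/j$ are smooth, and

$$\log\tilde w_a=\theta(\sigma)\log\frac aR+\sum_{j=1}^Jh^j\hat V_j(\sigma)+O(Rh^J).$$

For $\sigma\le2$ this is Taylor's theorem. For $\sigma\ge2$ it follows by taking logarithms in (3.3) and expanding. Summed against $a^n$, the remainder is negligible for $J$ large. So are the explicit terms with $a>a_*$, which we now restore.

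We apply the Euler–Maclaurin formula of high order $p$. For $h^ja^n\hat V_j$ its remainder is $O(R^{n+1-p/3})$. By (3.6), this function and its derivatives are $O(R^{-2})$ for bounded $a$. Its sum therefore equals its integral over $a>0$, up to $O(R^{-2})$.

For $a^n\theta\log(a/R)$, split the sum at a lattice point $A$ near $R/2$. Above $A$ the remainder is again $O(R^{n+1-p/3})$. Below $A$ we have $\theta=1$. There the classical expansions of $\sum a^n\log a$ and $\sum a^n$ give the integral over $(0,A)$, boundary terms at $A$, and the constants $-\zeta'(-n,\alpha)$ and $\zeta(-n,\alpha)$. The boundary terms from the two sides of $A$ cancel.

In the resulting integral we may replace $\theta$ by $\chi_{\sigma>0}$ and $\hat V_j$ by $V_j$, at a cost $O(R^{n+1}h^{J+1})$. Since $\int_0^Ra^n\log(a/R)\,da=-R^{n+1}/(n+1)^2$, this gives (3.7). ∎

**Proposition 3.** *For every $d\ge2$ there are constants $A_j,B_j$, determined by (2.10), (3.7) and (3.8), such that*

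$$\log P_d(R)=\sum_{0\le j\le3(d+1)/2}A_jR^{d+1-2j/3}+\sum_{1\le j\le(d+1)/2}B_jR^{d+1-2j}\log R+C_d+O(R^{-1/3}), \tag{3.9}$$

*where $C_d=-\sum_n\gamma_n\zeta'(-n,d/2)$. For even $d$, $C_d$ is the whole constant term. The leading terms are those of (1.4), and for $d=2$ the expansion is (1.5).*

*Proof.* By (3.6) there are constants $m_{ij}$ such that, as $T\to\infty$,

$$\int_{-\infty}^T\sigma^iV_j\,d\sigma\sim m_{ij}+\sum_{l\ge0}v_{jl}\frac{T^{i+1-2j-3l}}{i+1-2j-3l}.$$

A fraction with exponent zero is to be read as $\log T$. Expand $(1-h\sigma)^n$ in (3.8) and put $T=1/h$. The constants $m_{ij}$ produce the powers $R^{n+1-2(i+j+1)/3}$. The other terms produce $R^{n+1-2j-2l}$, possibly times $\log R$.

Now $\log P_d=\sum_n\gamma_n\Sigma_n(d/2)$, with $n\equiv d\pmod 2$. For odd $d$, the terms $\zeta(-n,d/2)\log R$ of (3.7) belong to the second sum in (3.9). For even $d$ they cancel, because $G_d$ vanishes at $1,\dots,d/2-1$ and $\zeta$ vanishes at the negative even integers. This proves (3.9).

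To find the leading terms, use $\sum_{i\ge2}\binom ni\frac{(-1)^i}{i-1}=nH_n-n$. The expansion just described begins

$$\begin{aligned}\mathcal I_n={}&m_{01}R^{n-1/3}+\Big(m_{02}-nm_{11}+\frac{nH_n-n-1}8-\frac n{12}\log R\Big)R^{n-1}\\&+\Big(m_{03}-nm_{12}+\binom n2m_{21}\Big)R^{n-5/3}+O(R^{n-7/3}).\end{aligned} \tag{3.10}$$

Five of the six constants here are fixed by the exact values (2.1). Indeed (2.9) gives

$$\Sigma_0(1)=-\log I_0(R)=-R+\tfrac12\log(2\pi R)-\frac1{8R}+O(R^{-2}),\qquad \Sigma_1(1)=-\frac{R^2}4 .$$

Compare these with (3.7) and (3.10). The first yields $m_{01}=m_{02}=m_{03}=0$. The second then yields $m_{11}=-\zeta'(-1)-\frac18$ and $m_{12}=0$. So for $n\ge1$,

$$\mathcal I_n=nR^{n-1}\Big(\zeta'(-1)+\frac{H_{n-1}}8-\frac{\log R}{12}\Big)+\binom n2\mathfrak m\,R^{n-5/3}+O(R^{n-7/3}), \tag{3.11}$$

where

$$\mathfrak m=m_{21}=\int_{-\infty}^\infty\Big(\sigma^2\big(\sigma_+-Q_0(\sigma)^2\big)-\tfrac18\chi_{\sigma>0}\Big)\,d\sigma. \tag{3.12}$$

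The values of $\gamma_d$ and $\gamma_{d-2}$ now give (1.4). For $d=2$ we have $G_2(a)=a^2$, so $C_2=-\zeta'(-2)=\zeta(3)/4\pi^2$. ∎

## 4. Holes of general shape

### 4.1. Envelopes and the result from [5]

Let $S$ be a convex body and put $\psi_S(y)=\max_{\xi\in S}(-\xi\cdot y)$. Let $\mathcal P_S$ be the set of plurisubharmonic functions $u$ on $\mathbb C^d$ for which $u(z)-\psi_S(\operatorname{Im}z)$ is bounded above. If $f\neq0$ lies in the range of $\Pi_{RS}$, then $R^{-1}\log|f|\in\mathcal P_S$.

For $\varphi$ bounded and uniformly continuous on $\mathbb R^d$, define

$$U^S_\varphi=\sup\{u\in\mathcal P_S:\ u\le\varphi\text{ on }\mathbb R^d\},\qquad \mu^S_\varphi=\frac1{d!}\Big(\frac i\pi\partial\bar\partial U^S_\varphi\Big)^d. \tag{4.1}$$

The product is that of Bedford and Taylor [2], which applies by Lemma 3 below. For example, $\mu_0^S=(2\pi)^{-d}|S|\,dx$ is the density of the gas. Translating $S$ does not change $\mu_\varphi^S$, so we assume that $0$ is an interior point of $S$.

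**Lemma 3.** *The envelope $U^S_\varphi$ is uniformly continuous and belongs to $\mathcal P_S$.*

*Proof.* Let $u$ be a competitor in (4.1). The function $\tau\mapsto u(x+\tau y)-\psi_S(y)\operatorname{Im}\tau$ is subharmonic and bounded above in the upper half-plane. Hence

$$u(x+iy)\le\psi_S(y)+\frac1\pi\int_{\mathbb R}\frac{\varphi(x+\tau y)}{1+\tau^2}\,d\tau. \tag{4.2}$$

It follows that $u(x+z)\le\varphi(x)+\eta(|z|)$ for $x\in\mathbb R^d$ and $z\in\mathbb C^d$, where $\eta(0+)=0$ and $\eta$ does not depend on $u$. So $u(\cdot+z)-\eta(|z|)$ is again a competitor, and the envelope is uniformly continuous. It is therefore plurisubharmonic, and (4.2) gives its growth. ∎

We need the following periodic result. Let $\Delta$ be a $d$-dimensional convex polytope with vertices in $\Gamma=(2\pi/L)\mathbb Z^d$, and let $\mathcal C=[-L/2,L/2)^d$. Let $T_k^\Delta$ be the span of the functions $e^{i\eta\cdot x}$ with $\eta\in k\Delta\cap\Gamma$. For a continuous $L$-periodic $\varphi$, let $(f_j)$ be an orthonormal basis of $T_k^\Delta$ in $L^2(\mathcal C,e^{-2k\varphi}dx)$. Then, weakly on the torus,

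$$k^{-d}\sum_j|f_j|^2e^{-2k\varphi}\,dx\ \longrightarrow\ \mu^\Delta_\varphi\qquad(k\to\infty). \tag{4.3}$$

This is the toric case of [5, Theorem B]. That theorem states that, for a big line bundle and a Bernstein–Markov measure on a non-pluripolar compact set with continuous weight, the Bergman measures converge to the equilibrium measure.

To apply it, take a smooth projective toric variety whose fan refines the normal fan of $\Delta$, with coordinates $e^{2\pi iz_j/L}$ and the line bundle of $\Delta$. The sections of its $k$-th power form $T_k^\Delta$, and its plurisubharmonic weights are the periodic members of $\mathcal P_\Delta$. The envelope $U_\varphi^\Delta$ is itself periodic, so it is the equilibrium weight. For the Bernstein–Markov property, approximate $e^{-\varphi}$ uniformly by a trigonometric polynomial $p$ and apply Nikolskii's inequality to $fp^k$.

Let $D_k^\Delta(\varphi)$ be the determinant of the form $\int_{\mathcal C}|f|^2e^{-2k\varphi}$ relative to $\int_{\mathcal C}|f|^2$ on $T_k^\Delta$. Differentiating $\log D_k^\Delta(s\varphi)$ in $s$ and using (4.3) gives

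$$-\lim_{k\to\infty}k^{-d-1}\log D_k^\Delta(\varphi)=2\int_0^1ds\int_{\mathcal C}\varphi\,d\mu^\Delta_{s\varphi}. \tag{4.4}$$

### 4.2. From the torus to $\mathbb R^d$

For a continuous, compactly supported $\varphi\ge0$, put

$$Z_R(\varphi)=\det(1-g\Pi_{RS}g),\qquad g=\sqrt{1-e^{-2R\varphi}}.$$

This is the product of the eigenvalues $\alpha_1\le\alpha_2\le\dots\le1$ of the form $\int|f|^2e^{-2R\varphi}$ on the range of $\Pi_{RS}$.

**Proposition 4.** *We have*

$$-\lim_{R\to\infty}R^{-d-1}\log Z_R(\varphi)=2\int_0^1ds\int_{\mathbb R^d}\varphi\,d\mu^S_{s\varphi}.$$

*Proof.* Since $Z_R$ decreases with $R$, it suffices to take integer $R=k$. Fix $c>1$. Choose $\epsilon\in(0,c-1)$ and rational polytopes $\Delta_\pm$ such that, with $I=[-\epsilon,\epsilon]^d$,

$$c^{-1}S\subset\Delta_-,\qquad \Delta_-+I\subset S,\qquad S+I\subset\Delta_+,\qquad \Delta_++I\subset cS .$$

Take $L$ large in terms of $\epsilon$ and $\varphi$, and such that $\Gamma$ contains all the vertices. Let $\varphi_L$ be the periodization of $\varphi$, and put

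$$\omega(z)=\prod_{j=1}^d\frac{\sin\epsilon z_j}{\epsilon z_j}.$$

*Lower bound on $Z_k$.* The kernel $\Pi_{kS}$ is the average, over $\xi$ in a cell of $\Gamma$, of the kernels

$$L^{-d}\sum_{\eta\in\Gamma,\ \xi+\eta\in kS}e^{i(\xi+\eta)\cdot(x-y)} .$$

Each defines a projection on $L^2(\mathcal C)$. For large $k$ it is dominated by the projection onto $e^{i\xi\cdot x}T_k^{\Delta_+}$. As $\log\det$ is concave and monotone,

$$Z_k(\varphi)\ge D_k^{\Delta_+}(\varphi_L). \tag{4.5}$$

*Upper bound on $Z_k$.* Let $\rho_k$ be the probability density proportional to $\omega^{2\lfloor k/2\rfloor}$, and put $W=\chi_{\mathcal C}*\rho_k$. Then $W\ge0$, its Fourier transform is supported in $kI$, and $\sum_{n\in\mathbb Z^d}W(x+Ln)=1$. For large $k$ we have $W\ge3^{-d}$ on $\mathcal C$. Since $\epsilon L$ is large, we also have $1-W\le e^{-2k\max\varphi}$ on the support of $\varphi$.

For $f\in T_k^{\Delta_-}$ the function $Wf$ lies in the range of $\Pi_{kS}$. It satisfies $\int|Wf|^2\ge9^{-d}\int_{\mathcal C}|f|^2$ and

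$$\int|Wf|^2e^{-2k\varphi}\le\int_{\mathcal C}|f|^2\big(We^{-2k\varphi}+1-W\big)\le2\int_{\mathcal C}|f|^2e^{-2k\varphi}.$$

By the min–max principle, for $j\le\dim T_k^{\Delta_-}=O(k^d)$ the eigenvalue $\alpha_j$ is at most $2\cdot9^d$ times the $j$-th eigenvalue on the torus. The other $\alpha_j$ are at most $1$. So

$$\log Z_k(\varphi)\le\log D_k^{\Delta_-}(\varphi_L)+O(k^d). \tag{4.6}$$

*Convergence of the two bounds.* For $\Delta=\Delta_\pm$ and $0\le s\le1$ we claim that

$$c^{-1}U^S_{s\varphi}\le U^\Delta_{s\varphi_L}\le c\,U^S_{s\varphi}-\log|\omega| .$$

The left side is a competitor for the middle envelope. For the second inequality, note that $\log|\omega|\le0$ on $\mathbb R^d$, and that $\log|\omega|\le-\max\varphi$ on $\mathbb R^d\setminus\mathcal C$. Hence $c^{-1}(U^\Delta_{s\varphi_L}+\log|\omega|)$ is a competitor for $U^S_{s\varphi}$.

Now let $c\downarrow1$, so that $\epsilon\to0$ and $\log|\omega|\to0$ locally uniformly. The periodic envelopes then converge to $U^S_{s\varphi}$ locally uniformly, and uniformly in $s$. By [2] their Monge–Ampère measures, which are carried by $\mathbb R^d$, converge weakly and have locally bounded masses. So for both $\Delta_+$ and $\Delta_-$ the right side of (4.4), with weight $\varphi_L$, tends to the asserted limit. Together with (4.5) and (4.6) this proves the proposition. ∎

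### 4.3. The hole probability

Let $\Omega$ be nonempty, bounded and open. Assume that every point of $\Omega^c$ is the vertex of a cone of fixed height and opening contained in $\Omega^c$. Every bounded Lipschitz domain has this property. Put $\varphi_\Omega(x)=\operatorname{dist}(x,\Omega^c)^{1/2}$.

**Proposition 5.** *For every such $\Omega$ and every convex body $S$,*

$$-\lim_{R\to\infty}\frac{\log P(R\Omega;S)}{R^{d+1}}=2\int_0^\infty ds\int_\Omega\varphi_\Omega\,d\mu^S_{s\varphi_\Omega}, \tag{4.7}$$

*and this number is finite and positive.*

*Proof.* We first find $M$ such that every $u\in\mathcal P_S$ with $u\le0$ on $\Omega^c$ satisfies $u\le M\varphi_\Omega$ on $\mathbb R^d$.

Let $D=\operatorname{diam}\Omega$ and $\varrho=\max_{\xi\in S}|\xi|$. For $x\in\Omega$ and a real unit vector $e$, consider

$$\tau\mapsto u(x+\tau e)-\varrho\operatorname{Re}\sqrt{D^2-\tau^2}.$$

This is subharmonic and bounded above in the plane slit along the real rays $|\tau|\ge D$, and it is nonpositive on the slits. Hence $u(x)\le\varrho D$. By (4.2), $u(z)\le\varrho(D+|\operatorname{Im}z|)$ everywhere.

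Now let $x$ have small distance $\delta$ from $\Omega^c$. The cone at a nearest point of $\Omega^c$ gives a direction $e$ with $x+\tau e\in\Omega^c$ for $C\delta\le\tau\le r$, where $C$ and $r$ are fixed. Let $\mathcal G$ be the Green function of the complement of $[C\delta,r]$ with pole at infinity. The maximum principle inside the ellipse $\mathcal G=1$ gives $u(x)\le C'\mathcal G(0)=O(\sqrt\delta)$. So $M$ exists, and any larger $M$ also serves. Put $\varphi=M\varphi_\Omega$.

Let $f$ lie in the range of $\Pi_{RS}$, normalized so that $\max_{\Omega^c}|f|=|f(x_0)|=1$ with $x_0\in\Omega^c$. By the above, $R^{-1}\log|f|\le U^S_\varphi$. In particular $\int_\Omega|f|^2e^{-2R\varphi}\le|\Omega|$.

Fix $\epsilon>0$. By Lemma 3, $|f|\le e^{\epsilon R}$ on a complex ball about $x_0$ whose radius does not depend on $f$ or $R$. Cauchy's estimate then gives $|f|\ge\frac12$ within distance $c_\epsilon e^{-\epsilon R}$ of $x_0$. By the cone condition, $\int_{\Omega^c}|f|^2\ge c'_\epsilon e^{-d\epsilon R}$. Therefore, for all $f$ in the range,

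$$\int_{\Omega^c}|f|^2\le\int|f|^2e^{-2R\varphi}\le C_\epsilon e^{d\epsilon R}\int_{\Omega^c}|f|^2 .$$

Let $\beta_1\le\beta_2\le\cdots$ be the eigenvalues of the form on the left. Their product is $P(\Omega;RS)=P(R\Omega;S)$, and $\sum_j(1-\beta_j)=O(R^d)$. By the min–max principle,

$$\beta_j\le\alpha_j\le\min(1,C_\epsilon e^{d\epsilon R}\beta_j).$$

Only $O(R^d)$ of the $\beta_j$ lie below $\frac12$. For the others, $\log(\alpha_j/\beta_j)\le2(1-\beta_j)$. Hence

$$0\le\log Z_R(\varphi)-\log P(R\Omega;S)\le C\epsilon R^{d+1}+O_\epsilon(R^d).$$

Proposition 4 now gives (4.7) with $\int_0^M$ in place of $\int_0^\infty$. This holds for every large $M$, so (4.7) follows and its value is finite. Positivity follows from (1.4), applied to balls inscribed in $\Omega$ and $S$. ∎

**Remark.** By (1.2), Proposition 5 also covers a convex hole with a non-convex Lipschitz Fermi sea. If neither set is convex we have not proved that the limit exists. Inscribed and circumscribed balls still give $\log P(R\Omega;S)\asymp-R^{d+1}$ for all bounded measurable sets with nonempty interior.

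## 5. Numerical and other checks

No proof above relies on this section.

Applying (3.7) and (3.11) formally with $d=1$, where $G_1(a)=2a$ and $\alpha=\frac12$, returns every term of (1.3).

Let $F_2$ be the Tracy–Widom distribution function. Then $V_1$ is the second derivative of $\log F_2(-2^{1/3}\sigma)+\sigma_+^3/6$. The value found for $m_{11}$ is equivalent to the known constant $c_0=\frac1{24}\log2+\zeta'(-1)$ in the left tail of $F_2$ [9], [1]. The proof in [1] also sums ratios of determinants across the transition. Two integrations by parts give

$$\mathfrak m=2^{2/3}\int_{-\infty}^\infty\Big(\log F_2(s)+\chi_{s<0}\Big[\frac{|s|^3}{12}+\frac{\log|s|}8-c_0\Big]\Big)ds .$$

A coarse quadrature, without rigorous error control, gives $\mathfrak m\approx-0.103$. With this value (1.5) is already accurate for small $R$, and the differences are consistent with a term of order $R^{-1/3}$.

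| $R$ | $1$ | $2$ | $4$ |
|---|---|---|---|
| $\log P_2(R)$ | $-0.279$ | $-1.393$ | $-8.502$ |
| explicit terms of (1.5) | $-0.265$ | $-1.381$ | $-8.492$ |

## Appendix

**Lemma 4.** *For each $f\in\mathcal S^\nu$ there is $u\in\mathcal S^{\nu-1}$ with $\mathcal Lu=f$.*

*Proof.* The potential $6Q_0^2-2\sigma$ equals $4\sigma+O(\sigma^{-2})$ at $+\infty$. At $-\infty$ it equals $-2\sigma$ up to an exponentially small term. Let $u_\pm$ be the solutions of $\mathcal Lu=0$ that are recessive at $\pm\infty$.

These solutions are independent. Otherwise some $u\ne0$ with $\mathcal Lu=0$ would decay at both ends. Since $Q_0''/Q_0=2Q_0^2-2\sigma$, integration by parts would then give the contradiction

$$0=\int u\,\mathcal Lu=\int Q_0^2\Big(\big((u/Q_0)'\big)^2+4u^2\Big).$$

Normalize so that $u_+u_-'-u_+'u_-=1$, and put

$$(\mathcal Kf)(\sigma)=u_+(\sigma)\int_{-\infty}^\sigma u_-f+u_-(\sigma)\int_\sigma^\infty u_+f .$$

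Then $\mathcal L\mathcal Kf=f$.

At $-\infty$ the Liouville–Green estimates give $u_-=O(Q_0)$ and $u_+=O(1/Q_0)$, with an extra factor $|\sigma|^{1/2}$ for the derivatives. So $\mathcal Kf$ and $(\mathcal Kf)'$ are $O(|\sigma|^CQ_0)$. The equation gives the same type of bound for higher derivatives.

At $+\infty$ the same estimates give $|u_\pm|\asymp\sigma^{-1/4}\exp(\mp\frac43\sigma^{3/2})$. So $\mathcal K$ maps a function that is $O(\sigma^\mu)$ to one that is $O(\sigma^{\mu-1})$, with derivative $O(\sigma^{\mu-1/2})$.

The equation $\mathcal Lu=f$ determines recursively a formal solution $\sum_l u_l\sigma^{\nu-1-3l}$. Let $u^{[n]}$ be the sum of its first $n$ terms, cut off smoothly to $\sigma\ge1$. Then

$$\mathcal Kf-u^{[n]}=\mathcal K\big(f-\mathcal Lu^{[n]}\big)=O(\sigma^{\nu-1-3n}).$$

By the equation, each derivative of this difference loses at most a fixed power of $\sigma$. As $n$ is arbitrary, $\mathcal Kf\in\mathcal S^{\nu-1}$. ∎
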